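\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\def\Sym{\mathop{\rm Sym}\nolimits}
\def\vol{\mathop{\rm vol}\nolimits}
\def\ord{\mathop{\rm ord}\nolimits}
\def\tX{{\widetilde X}}
\def\cB{{\mathcal B}}
\def\cH{{\mathcal H}}
\def\e{\varepsilon}

\begin{document}
\title{Hyperbolic groups and bigness of cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complex projective manifold has a big cotangent bundle if its fundamental group has a generically large representation onto a non-elementary subgroup of a word hyperbolic group. No linearity or curvature assumption is made. In particular, surfaces of general type with an infinite hyperbolic fundamental group satisfy the Green--Griffiths--Lang conjecture. We also prove bigness for the K\"ahler hyperbolic manifolds whose fundamental group has rapid decay. Both results follow from a lower bound for the number of twisted symmetric differentials by the size of certain product sets in the fundamental group.

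\

R\'ESUM\'E: Le fibr\'e cotangent d'une vari\'et\'e projective complexe est gros d\`es que son groupe fondamental admet une repr\'esentation g\'en\'eriquement large d'image un sous-groupe non \'el\'ementaire d'un groupe hyperbolique. Il en va de m\^eme des vari\'et\'es K\"ahler-hyperboliques dont le groupe fondamental est \`a d\'ecroissance rapide. On minore pour cela le nombre de diff\'erentielles sym\'etriques tordues par le cardinal de certains ensembles produits dans le groupe fondamental.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: Cotangent bundles and fundamental groups.}

Throughout, $X$ is a connected complex projective manifold of dimension $n>0$. Its cotangent bundle is \emph{big} if the line bundle $\mathcal O(1)$ on $\mathbb P(\Omega^1_X)$ is big, that is, if $h^0(X,\Sym^m\Omega^1_X)$ grows like $m^{2n-1}$.

Let $\rho:\pi_1(X)\to\Gamma$ be a surjective homomorphism, and let $\tX\to X$ be the associated Galois cover.

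\begin{definition}[\cite{Ca94}, \cite{Ko}]
We say that $\rho$ is generically large if no irreducible compact analytic subset of positive dimension passes through a very general point of $\tX$. We say that $\pi_1(X)$ is generically large if its identity map is.
\end{definition}

Much is known when $\Gamma$ is linear. If it is infinite, $X$ carries a nonzero symmetric differential (\cite{BKT}). If $\rho$ is generically large, with Zariski dense image in an almost simple complex algebraic group, $X$ is of general type (\cite{Zuo}). If $\rho$ underlies a polarised variation of Hodge structure with generically immersive period map, $\Omega^1_X$ is big (see \cite{BKT}). The proofs use Hodge theory and harmonic maps to symmetric spaces and buildings. They do not reach all projective groups, since some infinite ones have no nontrivial finite quotient (\cite{HW}).

For groups which are negatively curved only in the large, the question goes back to Gromov. He called $X$ \emph{K\"ahler hyperbolic} if some K\"ahler form has a bounded primitive on the universal cover. This holds, for example, if $\pi_1(X)$ is word hyperbolic and $\pi_2(X)=0$. He showed that $K_X$ is then big, and asked about the ampleness of $K_X$ and of $\Omega^1_X$ (\cite{Gr}). In fact $K_X$ is ample, while products of curves show that $\Omega^1_X$ need not be (\cite{ChY}). Bigness is the natural substitute. Being birational, it can also be asked for without any condition on the K\"ahler class.

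\begin{question}\label{Q}
Is $\Omega^1_X$ big in the following two situations?

1. $\pi_1(X)$ is generically large and word hyperbolic.

2. $X$ is K\"ahler hyperbolic.
\end{question}

We answer the first part completely, and the second one under an assumption on the group.

\smallskip

{\bf 1. Hyperbolic groups.} (\S\ref{Shyp})

A group is \emph{elementary} if it is virtually cyclic, finite groups included.

\begin{theorem}\label{main}
Assume that $\rho$ is generically large, and that $\Gamma$ is a non-elementary subgroup of a word hyperbolic group. Then $\Omega^1_X$ is big.
\end{theorem}

The subgroup need not be quasiconvex or finitely presented, and $X$ may contain rational or elliptic curves. An infinite K\"ahler group is never elementary, because its finite index subgroups have even first Betti number. Thus Question \ref{Q}.1 has a positive answer.

\begin{remark}
The conclusion fails for elementary groups: on a simple Abelian surface, any surjection $\pi_1(X)\to\mathbb Z$ is generically large. It also fails if $\Gamma$ is merely assumed to be non-amenable, as the product of an elliptic curve with a curve of genus $2$ shows.
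\end{remark}

\smallskip

{\bf 2. K\"ahler hyperbolic manifolds.} (\S\ref{SRD})

A finitely generated group has \emph{rapid decay} if there are $C,r$ such that $\|f*g\|_2\le C(1+R)^r\|f\|_2\|g\|_2$ for all finitely supported functions $f,g$, with $f$ supported in the ball of radius $R$. Examples are hyperbolic groups, mapping class groups, groups acting geometrically on CAT(0) cube complexes, and finitely generated subgroups of products of these (see \cite{Ch}).

\begin{theorem}\label{tRD}
If $X$ is K\"ahler hyperbolic and $\pi_1(X)$ has rapid decay, then $\Omega^1_X$ is big.
\end{theorem}

We do not know how to remove the second assumption.

\smallskip

{\bf 3. Surfaces, and arbitrary groups.} (\S\ref{Srem})

For surfaces of general type, largeness can be dropped from Theorem \ref{main}, and the Green--Griffiths--Lang conjecture follows (Corollary \ref{csurf}). For arbitrary $\Gamma$, we show that generic largeness forces more twisted symmetric differentials than on an Abelian variety, unless $\Gamma$ is virtually nilpotent (Theorem \ref{tgap}).

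\smallskip

All of these results rest on Theorem \ref{tprod}. To a point $z\in\tX$ and an integer $M$, we attach the set $V\subset\Gamma$ of the places where all bounded sections of a fixed ample bundle vanishing to order $M$ at $z$ are small. It has about $M^n$ elements, and $|V^{-1}V|$ bounds from below, up to a constant, the number of twisted symmetric differentials of degree less than $2M$. If $\Omega^1_X$ is not big, $V^{-1}V$ is thus much smaller than $|V|^2$. In a hyperbolic group, this forces most of $V$ into few cosets of a uniquely determined elementary subgroup. Moving $z$ shows that $\Gamma$ normalises this subgroup.

The comparison of $L^2$ sections on a cover with sections on a formal neighbourhood is the method of Napier and Ramachandran for Nori's weak Lefschetz theorem (\cite{NR}). For ball quotients, the relation between symmetric differentials and holomorphic functions on $(\tX\times\tX)/\Gamma$ is studied in \cite{Ad} and \cite{LS}. The principle that many coincidences among products force periodicity comes from the work on product sets in \cite{Ra}, \cite{Saf}, \cite{DS}.

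\section{Symmetric differentials and product sets.}\label{Sprod}

We fix a word metric on $\Gamma$, invariant under left translations, and a relatively compact Borel fundamental domain $D\subset\tX$. The sets $\gamma D$ are called \emph{cells}. For an ample line bundle $A$, chosen in \S\ref{peak}, put:
$$P(M):=\sum_{0\le m<M}h^0(X,\Sym^m\Omega^1_X\otimes A^{2}).$$
The letters $c,C$ denote positive constants, independent of $M$ and of the points considered, which may change from line to line.

\begin{theorem}\label{tprod}
Assume that $\rho$ is generically large. For each $M\ge n$, there are a nonempty connected $\Gamma$-invariant open set $\tX_M\subset\tX$, and finite sets $V_M(z)\subset\Gamma$ for $z\in\tX_M$, such that:

1. $|V_M(z)|\ge cM^n$, and $V_M(z)$ has diameter at most $CM^n$.

2. $|V_M(z)^{-1}V_M(z)|\le C\,P(2M)$.

3. $V_M(\gamma z)=\gamma V_M(z)$ for all $\gamma\in\Gamma$.

4. $V_M(z)\subset V_M(z')$ for all $z'$ close enough to $z$.
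\end{theorem}

It will be compared with the following standard bound.

\begin{lemma}\label{lnotbig}
If $\Omega^1_X$ is not big, then $P(M)\le CM^{2n-1}$.
\end{lemma}

\begin{proof}
Let $\pi:\mathbb P(\Omega^1_X)\to X$ be the projection, and $H$ a smooth very ample divisor with $H-2\pi^*A$ ample. For $m>0$, the bundle $\mathcal O(m)\otimes\pi^*A^2(-H)$ has no nonzero section, since $\mathcal O(m)$ would otherwise be the sum of an ample and of an effective divisor. So the sections of $\mathcal O(m)\otimes\pi^*A^2$ restrict injectively to $H$, which has dimension $2n-2$.
\end{proof}

\subsection{Peak sections.}\label{peak}

We use the following form of the $L^2$ existence theorem (\cite{Dem}, Th\'eor\`eme 5.1). Let $(Y,\omega)$ be a complete K\"ahler manifold of dimension $d$, with a line bundle whose possibly singular metric has curvature at least $\omega$. Then any $\bar\partial$-closed $L^2$ form $f$ of type $(d,1)$ with values in this bundle is $\bar\partial v$ for some $v$ with $\|v\|_2\le C\|f\|_2$, the constant being absolute.

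Take $A:=K_X\otimes L^k$ with $L$ ample and $k$ large. Equip it with a metric whose curvature $\omega$ is a K\"ahler form, normalised so that $\omega+dd^c\log|s|$ is the current of the divisor of $s$, for any local section $s$. All metrics are lifted to covers.

Let $Y$ be any connected cover of $X$ (resp.\ of $X\times X$), and let $\cH(Y)$ be the Hilbert space of holomorphic $L^2$ sections of $A$ (resp.\ of $A\boxtimes A$) on $Y$. There is $C_0\ge1$ such that, for each $w\in Y$:

(a) $|s(w)|\le C_0\|s\|_{L^2(B(w,1))}$ for all $s\in\cH(Y)$.

(b) Some $s\in\cH(Y)$ has $|s(w)|=1$ and $\|s\|_2\le C_0$.

Indeed, (a) is the mean value inequality. For (b), apply the $L^2$ theorem with a weight having a logarithmic pole at $w$, cut off in a small coordinate ball. These balls lift to $Y$, so $k$ and $C_0$ depend only on $X$ and $L$. We fix from now on $\delta:=1/(6C_0^2)$.

\begin{lemma}\label{lcover}
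Let $\cH_0\subset\cH(Y)$ be a closed subspace of finite codimension $r$. The set of all $w\in Y$ such that $|s(w)|\le3\delta\|s\|_\infty$ for every $s\in\cH_0$ is covered by at most $4C_0^4r$ balls of radius $2$.
\end{lemma}

\begin{proof}
For $w$ in this set, write the section given by (b) as $s_0+s_1$, with $s_0\in\cH_0$ and $s_1\in\cH_0^\perp$. By (a), $|s_0(w)|\le3\delta C_0^2=1/2$, and so $|s_1(w)|\ge1/2$. If $\sigma_1,\dots,\sigma_r$ is an orthonormal basis of $\cH_0^\perp$, we get $\sum_i|\sigma_i(w)|^2\ge1/(4C_0^2)$. Sum this over a family of such points with mutual distances at least $2$. By (a), the sum is at most $C_0^2r$. The family thus has at most $4C_0^4r$ elements, and it suffices to take a maximal one.
\end{proof}

\subsection{The sets $V_M(z)$.}

Let $\cB$ be the Banach space of bounded holomorphic sections of $A$ on $\tX$. Define:
$$e_M(z,x):=\sup\{|s(x)|\ :\ s\in\cB,\ \|s\|_\infty\le1,\ \ord_zs\ge M\},$$
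$$Z_M(z):=\{x\in\tX\ :\ e_M(z,x)<\delta\}.$$
By Montel's theorem, $e_M$ is continuous in $x$ and upper semicontinuous in $z$.

The sections in $\cH(\tX)$ vanishing to order $M$ at $z$ have codimension at most $M^n$. By Lemma \ref{lcover}, $Z_M(z)$ is thus covered by $4C_0^4M^n$ balls of radius $2$. Each of these meets at most $7$ of the shells $\{R\le d(z,\cdot)\le R+1\}$, $R\in\mathbb N$. Hence, with $C_1:=30C_0^4$:
\begin{equation}\label{shell}
Z_M(z)\text{ is bounded, and misses one such shell with }1\le R<C_1M^n.
\end{equation}

\begin{definition}
$V_M(z)$ is the set of all $\gamma\in\Gamma$ such that $\gamma D$ contains a point $x\in Z_M(z)$ with $d(z,x)<C_1M^n$.
\end{definition}

Claim 3 of Theorem \ref{tprod} is clear, and Claim 4 follows from the semicontinuity of $e_M$. The bound on the diameter holds because $\Gamma$ is quasi-isometric to $\tX$.

Let $\cH'$ be the space of holomorphic $L^2$ sections of $K_{\tX}\otimes A^2$. Let $\tX_M$ be the set of points at which $\cH'$ generates the jets of order $M-n$. It is $\Gamma$-invariant, and its complement is closed analytic, being defined by the vanishing of minors. So it is connected if it is not empty.

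\begin{lemma}\label{lsize}
If $\rho$ is generically large, a very general point $z_0$ of $\tX$ lies in $\tX_M$ for all $M\ge n$. Moreover, $|V_M(z)|\ge cM^n$ for all $z\in\tX_M$.
\end{lemma}

\begin{proof}
Since $\tX$ is not compact, $e_M(z,\cdot)$ is not identically zero, by \eqref{shell}. With $R$ as in \eqref{shell}, put $\psi:=\log e_M(z,\cdot)$ where $d(z,\cdot)<R+1$, and $\psi:=\max(\log e_M(z,\cdot),\log\delta)$ where $d(z,\cdot)>R$. The two definitions agree on the shell. We have $\psi\le0$ and $\omega+dd^c\psi\ge0$, so the $L^2$ theorem applies to $A^2$ with the weight $e^{-2\psi}$. By the Schwarz lemma, $e^\psi=O(d(z,\cdot)^M)$ near $z$. A holomorphic germ at $z$ which is square integrable for this weight thus vanishes to order at least $M-n+1$.

Take first $z=z_0$. The zero set of $e_M(z_0,\cdot)$ is closed analytic and bounded, hence compact, and so $z_0$ is an isolated point of it. Let $s$ be a germ of section of $K_\tX\otimes A^2$ at $z_0$, and $\chi$ a cut-off function with small support, equal to $1$ near $z_0$. Then $\bar\partial(\chi s)$ is square integrable for the weight. Solving $\bar\partial v=\bar\partial(\chi s)$, we get $\chi s-v\in\cH'$ with the same $(M-n)$-jet as $s$. Thus $z_0\in\tX_M$.

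Let now $z\in\tX_M$ be arbitrary. Put $Z':=\{\psi<\log\delta\}=Z_M(z)\cap B(z,R)$, and let $T$ be the $2$-neighbourhood of $Z'$. We have $z\in Z'$ and $\vol(T)\le C|V_M(z)|$. Let $\chi:\tX\to[0,1]$ be $1$-Lipschitz, equal to $0$ on the $1$-neighbourhood of $Z'$ and to $1$ outside $T$. For $s\in\cH'$, we can solve $\bar\partial v=\bar\partial(\chi s)$ with:
$$\int|v|^2\le\int|v|^2e^{-2\psi}\le C\delta^{-2}\int_T|s|^2.$$
Then $s':=\chi s-v$ lies in the subspace $\cH'_z\subset\cH'$ of sections with zero $(M-n)$-jet at $z$, and $\|s-s'\|_2^2\le C\int_T|s|^2$. If $s$ is orthogonal to $\cH'_z$, this gives $\|s\|_2^2\le C\int_T|s|^2$.

Sum this inequality over an orthonormal basis $(\sigma_i)$ of $(\cH'_z)^\perp$, which has dimension $\binom Mn$. Since $\sum_i|\sigma_i|^2\le C$ by the mean value inequality, we get $\binom Mn\le C\vol(T)$.
\end{proof}

\subsection{Sections vanishing along the diagonal.}

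Largeness is not used in this subsection. The next lemma is a linear analogue of the product property of pluricomplex Green functions (\cite{Ed}).

\begin{lemma}\label{lproduct}
Let $F$ be a bounded holomorphic section of $A\boxtimes A$ on $\tX\times\tX$, vanishing to order at least $2M$ at $(z,z)$. Then $|F(x,y)|\le3\delta\|F\|_\infty$ for all $x,y\in Z_M(z)$.
\end{lemma}

\begin{proof}
Identify $A_x$ isometrically with $\mathbb C$. The evaluation at $x$ has norm at most $\delta$ on the sections in $\cB$ vanishing to order $M$ at $z$. By the Hahn--Banach theorem, it can be written on $\cB$ as $J+J'$, where $\|J'\|\le\delta$ and $J$ vanishes on these sections. Thus $\|J\|\le2$, and $J$ is a linear combination of derivatives of order less than $M$ at $z$. It follows that $F_1(y'):=J(F(\cdot,y'))$ is a holomorphic section of $A$, bounded by $2\|F\|_\infty$, which vanishes to order at least $M$ at $z$. Hence:
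$$|F(x,y)|\le|F_1(y)|+|J'(F(\cdot,y))|\le2\delta\|F\|_\infty+\delta\|F\|_\infty.\qedhere$$
\end{proof}

The following proposition contains Claim 2, and so ends the proof of Theorem \ref{tprod}.

\begin{proposition}\label{pdiag}
Let $z\in\tX$, and let $V\subset\Gamma$ be such that $\gamma D$ meets $Z_M(z)$ for each $\gamma\in V$. Then $|V^{-1}V|\le C\,P(2M)$.
\end{proposition}

\begin{proof}
Let $W:=(\tX\times\tX)/\Gamma$, for the diagonal action. This is a cover of $X\times X$. The image $\Delta\subset W$ of the diagonal is a submanifold isomorphic to $X$, with conormal bundle $\Omega^1_X$. Let $\cH_0\subset\cH(W)$ consist of the sections vanishing to order at least $2M$ along $\Delta$. The filtration by the order of vanishing shows that its codimension is at most $P(2M)$.

The lift to $\tX\times\tX$ of any section in $\cH_0$ is bounded, by (a), and vanishes to order $2M$ at $(z,z)$. By Lemmas \ref{lproduct} and \ref{lcover}, the image of $Z_M(z)\times Z_M(z)$ in $W$ is covered by $4C_0^4P(2M)$ balls of radius $2$.

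The images $W_g$ of the sets $D\times gD$, $g\in\Gamma$, partition $W$ into pieces of equal volume and bounded diameter. So each of these balls meets a bounded number of them. Finally, if $a,b\in V$, the image of $Z_M(z)\times Z_M(z)$ meets the image of $aD\times bD$, which is $W_{a^{-1}b}$.
\end{proof}

\section{Hyperbolic groups.}\label{Shyp}

\subsection{Sets with few quotients.}

Let $G$ be a word hyperbolic group, with a fixed finite generating set. We recall three facts.

1. Each $g\in G$ of infinite order lies in a unique maximal elementary subgroup $E(g)$. This subgroup is its own normaliser, and it contains the centralisers of all nontrivial powers of $g$ (\cite{Ol}). We call the groups $E(g)$ \emph{axial}.

2. The finite subgroups of $G$ have bounded order. Hence each axial subgroup contains an infinite cyclic subgroup of index bounded in terms of $G$.

3. There is an integer $m_0$, depending only on $G$, with the following property. If $a,b$ have infinite order and no nontrivial powers of them commute, then $a^{m_0}$ and $b^{m_0}$ freely generate a free group. This is proved in \cite{Fu} for all acylindrical actions on hyperbolic graphs.

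\begin{lemma}\label{lforest}
There is a constant $C_G$ with the following property. Let $E\ne E'$ be axial subgroups. If a finite set $S\subset G$ is covered by $r$ right cosets of $E$, and also by $r$ right cosets of $E'$, then $|S|\le C_Gr$.
\end{lemma}

\begin{proof}
By the three facts above, there are cyclic subgroups $Z\subset E$ and $Z'\subset E'$, of index bounded in terms of $G$, which generate their free product. Consider the bipartite graph with an edge joining $Zs$ to $Z's$ for each $s\in S$. A cycle would give a nontrivial relation in $Z*Z'$. The graph is thus a forest, and has no more edges than vertices.
\end{proof}

\begin{proposition}\label{pinverse}
Let $0<\e<1$, and let $N$ be large in terms of $G$ and $\e$. Let $V\subset G$ satisfy:
\begin{equation}\label{small}
|V|=N,\qquad {\rm diam}(V)\le N^2,\qquad |V^{-1}V|\le N^{2-\e}.
\end{equation}
Then there is an axial subgroup $E$ such that at least $7N/8$ elements of $V$ lie in a union of at most $N^{1-\e/2}$ right cosets of $E$.
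\end{proposition}

We first deduce the main theorem from this proposition, which is proved in \S\ref{Sinverse}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma\subset G$, and put $\e:=1/(2n)$. Let $V,V'$ satisfy \eqref{small} with $|V\cap V'|\ge N-1$, and let $E,E'$ be subgroups as in Proposition \ref{pinverse}. At least $N/2$ elements of $V\cap V'$ are then covered both by $N^{1-\e/2}$ cosets of $E$ and by $N^{1-\e/2}$ cosets of $E'$. For $N$ large, Lemma \ref{lforest} gives $E=E'$. Thus $E=E(V)$ is uniquely determined by $V$, and is unchanged when one element of $V$ is replaced, as long as \eqref{small} is preserved. By uniqueness, $E(\gamma V)=\gamma E(V)\gamma^{-1}$.

Assume that $\Omega^1_X$ is not big. Take $M$ large and $N:=\lfloor cM^n\rfloor$, with $c$ as in Theorem \ref{tprod}. The inclusion $\Gamma\subset G$ is Lipschitz. By Theorem \ref{tprod} and Lemma \ref{lnotbig}, for each $z\in\tX_M$, the set $V_M(z)$ has subsets with $N$ elements, and all of them satisfy \eqref{small}. One can pass from any of these subsets to any other by replacing one element at a time. So they define the same axial subgroup, which we denote by $E_z$.

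By Claim 4 of Theorem \ref{tprod}, $E_z$ is locally constant in $z$. Since $\tX_M$ is connected, it is a fixed subgroup $E$. By Claim 3, $\gamma E\gamma^{-1}=E$ for all $\gamma\in\Gamma$. Hence $\Gamma\subset E$, and $\Gamma$ is elementary, a contradiction.
\end{proof}

\subsection{Counting branch points.}

We work in the Cayley graph of $G$, and write $|u|:=d(1,u)$ and $(u|v)_x:=\frac12(d(x,u)+d(x,v)-d(u,v))$. Fix an integer $\tau\ge1$ such that triangles are $\tau$-thin: on any two geodesics from $x$ to $u$ and to $v$, the points at the same distance $t\le(u|v)_x$ from $x$ are at most $\tau$ apart. Let $q$ be the number of elements of $G$ in a closed ball of radius $\tau$. The constants in $O(\cdot)$ depend only on the Cayley graph. Two points at distance $O(1)$ from all three sides of a triangle are at distance $O(1)$ from each other. See \cite{CDP} for these notions.

For each $u\ne1$, choose a neighbour of $u$ which is closer to $1$. This defines a spanning tree rooted at $1$. Its path $p_u(t)$, $0\le t\le|u|$, from $1$ to $u$ is a geodesic. Put:
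$$\beta(u,v):=p_u(\lfloor(u|v)_1\rfloor).$$
This point is at distance $O(1)$ from the three sides of any triangle with vertices $1,u,v$. The next lemma is obvious in a free group. It is a form of the linear bound for well-separated pair decompositions (\cite{CK}).

\begin{lemma}\label{lbranch}
For any finite $S\subset G$, we have $|\beta(S\times S)|=O(|S|)$.
\end{lemma}

\begin{proof}
Write $S=\{u_1,\dots,u_k\}$. Let $\alpha_i$ be the set of vertices of $p_{u_i}$ lying on no $p_{u_j}$ with $j<i$. The $\alpha_i$ are disjoint, and each of them is empty or a final segment of $p_{u_i}$. Let $S'$ be the union of $S$ and of the first vertices of the $\alpha_i$. Only $O(k)$ points are within $2\tau+1$ of $S'$, so it suffices to count the points $\beta(u,v)$ which are not.

For such a point, put $t:=\lfloor(u|v)_1\rfloor$ and $t^+:=t+\tau+1$. Both $p_u(t)$ and $p_v(t)$ are at distance more than $\tau+1$ from $S'$. Thus $p_u(t^+)$ and $p_v(t^+)$ are defined. They lie in some $\alpha_i$ and $\alpha_j$, and these two segments begin no later than time $t$. Up to time $t^+$, we have $p_u=p_{u_i}$ and $p_v=p_{u_j}$.

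These two paths are $\tau$-close up to time $t$. So the first vertex of one of $\alpha_i,\alpha_j$, namely the one which begins last, is within $\tau$ of a vertex of the other. As the segments are disjoint, there are at most $2qk$ such pairs $(i,j)$.

At time $t^+$, the two paths are at distance at least $2(t^+-(u|v)_1)>\tau$. The first integer time at which $p_{u_i}$ and $p_{u_j}$ are more than $\tau$ apart thus lies in $(t,t^+]$. Given $(i,j)$, this leaves at most $\tau+1$ values for $t$, hence for $\beta(u,v)=p_{u_i}(t)$.
\end{proof}

\subsection{Proof of Proposition \ref{pinverse}.}\label{Sinverse}

After a left translation, we may assume that $1\in V$. Fix an integer $k>1+8/\e$, and put $\theta:=1/(16q^2)$.

\smallskip

{\bf Step 1: a geodesic along which $V$ spreads.}
We construct integers $0=t_0<t_1<\dots<t_{k+1}\le N^2$ and vertices $y_i$ with $|y_i|=t_i$, such that the sets $V_i:=\{v\in V: y_i\in p_v\}$ decrease and satisfy $|V_i|\ge\theta^iN$.

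Start with $y_0=1$. Given $y_i$, let $t_{i+1}$ be the least $t>t_i$ such that each vertex $y$ with $|y|=t$ lies on $p_v$ for at most $|V_i|/(8q)$ elements $v\in V_i$. Some vertex at distance $t_{i+1}-1$ from $1$ lies on more than $|V_i|/(8q)$ of these paths. Since $N$ is large, one of its successors in the tree, of which there are at most $q$, lies on at least $\theta|V_i|$ of them. We take this successor as $y_{i+1}$.

Let $B_i$ be obtained by removing from $V_i$ all $v$ such that $|v|\ge t_{i+1}$ and $d(p_v(t_{i+1}),y_{i+1})\le\tau$. Then $|B_i|\ge\frac78|V_i|$, and:
\begin{equation}\label{gp}
t_i\le(b|v)_1<t_{i+1}\qquad\text{for all }b\in B_i,\ v\in V_{i+1}.
\end{equation}
The first inequality holds because $p_b$ and $p_v$ both contain $y_i$, and the second one by thinness.

The lengths $\ell_i:=t_{i+1}-t_i$ lie between $1$ and $N^2$. By the choice of $k$, there is an $i$ with $1\le i<k$ and $\ell_{i+1}\le N^{\e/4}\ell_i$. We fix it, and put:
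$$J:=[t_i,t_{i+1}],\qquad I:=[t_{i+1},t_{i+2}],\qquad p:=p_{y_{i+2}}.$$

\smallskip

{\bf Step 2: a partition of $B_0$ into few classes.}
Consider the subsets $a^{-1}B_{i+1}$ and $a^{-1}V_{i+2}$ of $V^{-1}V$, for $a\in B_0$. There are at most $2N$ of them, and each has density at least $\theta^{k+1}N^{\e-1}$. Choose repeatedly an element lying in the largest number of sets not yet met. We obtain a set $S$ which meets all of them, with:
$$|S|\le\theta^{-k-1}N^{1-\e}\log(2N)+1.$$

For $a\in B_0$, choose $b\in B_{i+1}$ and $v\in V_{i+2}$ such that $a^{-1}b,a^{-1}v\in S$. Put $s(a):=\lfloor(b|v)_1\rfloor$, which lies in $I$ by \eqref{gp}. The point $p(s(a))=p_v(s(a))$ is within $\tau$ of $p_b(s(a))$, and within $O(1)$ of $[b,v]$. Since $b,v\in V_1$, both $(a|b)_1$ and $(a|v)_1$ are less than $t_1\le s(a)$, by \eqref{gp}. Thinness of the triangles $(1,a,b)$ and $(1,a,v)$ shows that $p(s(a))$ is also within $O(1)$ of $[a,b]$ and of $[a,v]$. It is thus within $O(1)$ of $a\beta(a^{-1}b,a^{-1}v)$. By Lemma \ref{lbranch}, the element
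$$\kappa(a):=a^{-1}p(s(a))$$
takes only $O(|S|)$ values. Note that $a$ is determined by $\kappa(a)$ and $s(a)$. Note also that:
\begin{equation}\label{behind}
(a|p(s(a)))_1\le(a|v)_1<t_1.
\end{equation}

Divide $I$ into at most $10N^{\e/4}+1$ intervals of length at most $\ell_i/10$. Put $a$ and $a'$ in the same class if $\kappa(a)=\kappa(a')$, and if $s(a)$ and $s(a')$ lie in the same interval. For $N$ large, there are at most $N^{1-2\e/3}$ classes.

\smallskip

{\bf Step 3: shifts.}
Let $a,a'$ be in the same class, and write $s:=s(a)$ and $s':=s(a')$. We call $h:=a'a^{-1}$ a \emph{shift} of length $\sigma:=s'-s$. We have $|\sigma|\le\ell_i/10$, and $h^{-1}$ is a shift of length $-\sigma$. We claim that:
\begin{equation}\label{shift}
d(hp(t),p(t+\sigma))\le2\tau\qquad\text{whenever }t,t+\sigma\in J.
\end{equation}
Indeed, $ha=a'$ and $hp(s)=p(s')$, so $h$ maps a geodesic $[a,p(s)]$ to a geodesic $[a',p(s')]$. By \eqref{behind}, $(1|a)_{p(s)}>s-t_1\ge s-t\ge0$. So $p(t)$ is within $\tau$ of the point of $[a,p(s)]$ at distance $s-t$ from $p(s)$. In the same way, $p(t+\sigma)$ is within $\tau$ of the point of $[a',p(s')]$ at distance $s'-(t+\sigma)=s-t$ from $p(s')$. This proves \eqref{shift}.

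\smallskip

{\bf Step 4: the axial subgroup.}
Some class has at least $\frac78N^{2\e/3}$ elements, and $s$ is injective on it. There is thus a shift $g$ of length $\sigma_0\ge\frac12N^{2\e/3}$. In particular, $\ell_i\ge10\sigma_0$ is large. Let $t_*$ be an integer closest to the midpoint of $J$, and $x:=p(t_*)$. Starting from $x$, we can apply \eqref{shift} three times in succession, since the total displacement is at most $3\ell_i/10$.

We first get $d(x,gx)\le\sigma_0+2\tau$ and $d(x,g^2x)\ge2\sigma_0-4\tau$. An isometry for which $d(x,g^2x)-d(x,gx)$ exceeds a constant depending only on $\tau$ is loxodromic (\cite{CDP}, Chapitre 9, Lemme 2.2). So $g$ has infinite order, and we put $E:=E(g)$.

Next, for any shift $h$, the point $h^{-1}ghx$ is within $6\tau$ of $p(t_*+\sigma_0)$. As $G$ acts freely on the vertices, $h^{-1}gh$ takes only $O(1)$ values. If $h^{-1}gh=h_0^{-1}gh_0$, then $hh_0^{-1}$ centralises $g$, and so $h\in Eh_0$. The shifts therefore lie in $O(1)$ right cosets of $E$, and the same holds for each class.

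Thus $B_0$, which has at least $7N/8$ elements, is covered by $O(N^{1-2\e/3})$ right cosets of $E$. This number is at most $N^{1-\e/2}$ for $N$ large.\qed

\section{K\"ahler hyperbolic manifolds.}\label{SRD}

Here $\Gamma=\pi_1(X)$, and $X$ is K\"ahler hyperbolic. The diameter in Theorem \ref{tprod} can then be made logarithmic.

\begin{proposition}\label{plog}
Fix $z\in\tX$. For $M$ large, at least $cM^n$ cells meet $Z_M(z)\cap B(z,C\log M)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{tRD}, assuming Proposition \ref{plog}]
Let $V\subset\Gamma$ index these cells. The function $1_{V^{-1}}*1_V$ has sum $|V|^2$ and support $V^{-1}V$. By rapid decay, its $\ell^2$ norm is at most $C(\log M)^r|V|$. The Cauchy--Schwarz inequality and Proposition \ref{pdiag} give:
$$C\,P(2M)\ge|V^{-1}V|\ge cM^{2n}(\log M)^{-2r}.$$
We conclude by Lemma \ref{lnotbig}.
\end{proof}

\subsection{Proof of Proposition \ref{plog}.}

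Let $\omega_0=d\eta$ be the lift of a K\"ahler form of $X$, with $\eta$ bounded. Let $T$ be a smooth closed positive $(n-1,n-1)$-form on $\tX$, and $f$ a Lipschitz function with compact support. As in \cite{Gr}, Stokes' formula gives $\int f^2\omega_0\wedge T=-2\int f\,df\wedge\eta\wedge T$. Since $\omega$ and $\omega_0$ are comparable, the Cauchy--Schwarz inequality yields, with $C$ independent of $T$:
\begin{equation}\label{poincare}
\int f^2\,\omega\wedge T\le C\int df\wedge d^cf\wedge T.
\end{equation}

\smallskip

{\bf Step 1: a barrier.}
Let $\chi:\tX\to[0,1]$ be smooth, supported in a small coordinate ball $B$ centred at $z$, and equal to $1$ on a smaller ball $B'$. By the Schwarz lemma, there is $c>0$ such that, for $M$ large and $\nu:=cM$, any $s\in\cB$ with $\|s\|_\infty\le1$ and $\ord_zs\ge M$ satisfies $\log|s|\le-2\nu\chi$.

Since $\tX$ has bounded geometry, \cite{CY}, Theorem 4.4, gives a smooth function $h$, bounded together with its derivatives, such that $\omega_h:=\omega-dd^ch$ is a K\"ahler form equivalent to $\omega$, and:
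$$\omega_h^n=e^{\nu\chi-h}\omega^n.$$

This function tends to $0$ at infinity. Indeed, take a sequence of points realising the upper (resp.\ lower) limit of $h$ at infinity, and translate it into $D$. A limit of the translates of $h$ attains its maximum (resp.\ minimum), and solves the same equation with $\chi=0$. So this extremum is at most $0$ (resp.\ at least $0$). The maximum principle now gives $0\le h\le\nu$.

For $s$ as above, we have $\frac12\log|s|+h\le n\log2$. Otherwise, the left hand side would attain its maximum at a point where $s\ne0$. At this point $\omega_h\ge\omega/2$, and so $h-\nu\chi\le n\log2$, a contradiction. Hence there is $t_0\ge1$, independent of $M$, such that:
$$\{h\ge t_0\}\subset Z_M(z).$$

Put $T_j:=\omega_h^j\wedge\omega^{n-1-j}$ and $S:=\sum_{j=0}^{n-1}T_j$. Let $\mu:=\omega_h^n-\omega^n=-dd^ch\wedge S$. Its positive part $\mu^+$ is supported in $B$, and its negative part is at most $\omega^n$. If $f$ is a Lipschitz function on $\mathbb R$ vanishing on $(-\infty,t_0]$, then $f(h)$ has compact support, and for $T=T_j$ or $T=S$:
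\begin{equation}\label{flux}
\int f(h)\,(\omega_h-\omega)\wedge T=\int f'(h)\,dh\wedge d^ch\wedge T.
\end{equation}
Let $\lambda(t):=\min(1,\max(t-t_0,0))$ and $m:=\int\lambda(h)\mu^+$.

\smallskip

{\bf Step 2: $m\ge c\nu^n$.}
Put $\ell:=\nu/(4n)$ and $a_j:=\nu/4+j\ell$. Let $f_j$ be equal to $0$ below $a_j$, to $1$ above $a_{j+1}$, and affine in between. For $f=f_j$, the right hand side of \eqref{flux} is at least $c\ell\int f_j(h)^2\omega\wedge T$, by \eqref{poincare}. Taking $f_0\le\lambda$ and $T=S$, we get:
$$m\ge c\ell\int_{\{h\ge a_1\}}\omega_h^{n-1}\wedge\omega.$$
Taking $f_j$ and $T=T_{n-1-j}$, for $1\le j<n$, we get:
$$\int_{\{h\ge a_j\}}\omega_h^{n-j}\wedge\omega^j\ge c\ell\int_{\{h\ge a_{j+1}\}}\omega_h^{n-j-1}\wedge\omega^{j+1}.$$
Thus $m\ge c\nu^n\vol\{h\ge\nu/2\}$. The Chern--Levine--Nirenberg inequality gives $\int_{B'}\omega_h^n\le C\nu^n$, whereas $\omega_h^n\ge e^{\nu/2}\omega^n$ on $B'\cap\{h<\nu/2\}$. So $h\ge\nu/2$ on at least half of $B'$, for $M$ large.

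\smallskip

{\bf Step 3: localisation.}
For $R\ge1$, let $\zeta:=\max(1-d(\cdot,B)/R,0)$, and let $N_R$ be the number of cells meeting $\{h\ge t_0\}\cap\{\zeta>0\}$. We have:
$$m-CN_R\le\int\zeta\lambda(h)\mu=\int\zeta\lambda'(h)\,dh\wedge d^ch\wedge S+\int\lambda(h)\,d\zeta\wedge d^ch\wedge S.$$

The first term on the right is at most $CN_R$. Indeed, its integrand vanishes outside $\{t_0\le h\le t_0+1\}$. Near this set, $-h$ coincides with $\max(-h,-t_0-2)$, which is $\omega$-plurisubharmonic and bounded independently of $M$. The Chern--Levine--Nirenberg inequalities thus bound the contribution of each cell by a constant.

For the second term, put $g(t):=\lambda(t)\sqrt t$ and $Q:=\int_{\{h>t_0\}}h^{-1}dh\wedge d^ch\wedge S$. We have $g'(t)^2\le C/t$ for $t>t_0$. By the Cauchy--Schwarz inequality and \eqref{poincare}, this term is at most:
$$\frac CR\Big(\int g(h)^2\,\omega\wedge S\Big)^{1/2}Q^{1/2}\le\frac{CQ}R.$$
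Apply finally \eqref{flux} to $f(t):=\max(\log(t/t_0),0)$, which is at most $C\lambda(t)\log\nu$ on $[0,\nu]$. This gives $Q\le Cm\log\nu$.

If $R$ is a large enough multiple of $\log\nu$, the second term is thus at most $m/2$. Hence $N_R\ge cm\ge cM^n$.\qed

\section{Remarks on surfaces and on arbitrary groups.}\label{Srem}

\begin{corollary}\label{csurf}
Let $X$ be a surface of general type such that $\pi_1(X)$ maps onto a non-elementary subgroup $\Gamma$ of a hyperbolic group, for example such that $\pi_1(X)$ is infinite and hyperbolic. Then $\Omega^1_X$ is big. In particular, $X$ contains only finitely many rational or elliptic curves, and every entire curve of $X$ lies in one of them.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, we may assume that $\rho$ is not generically large. As $\Gamma$ is infinite, the $\Gamma$-reduction of $X$ (\cite{Ca94}, \cite{Ko}) is then a fibration $X\to B$ over a curve, and the fundamental group of its general fibre has a finite normal image in $\Gamma$. The quotient of $\Gamma$ by this image is not amenable, and is a quotient of the orbifold fundamental group of $B$. This orbifold is thus hyperbolic, and a finite \'etale cover of $X$ fibres over a curve of genus at least $2$.

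A surface of general type with such a fibration has a big cotangent bundle, and bigness descends under finite \'etale covers (\cite{Sak}; see also \cite{BDR}). The last assertion holds for all surfaces of general type with big cotangent bundle, by \cite{Bog} and \cite{McQ}.
\end{proof}

Campana defines in \cite{Ca22} the numerical dimension $\nu_1(X)\le n$ of the cotangent bundle. We only need that $\nu_1(X)\le k$ implies $h^0(X,\Sym^m\Omega^1_X\otimes A^2)=O(m^{n-1+k})$. Abelian varieties have $\nu_1=0$.

\begin{theorem}\label{tgap}
If $\rho$ is generically large and $\Gamma$ is not virtually nilpotent, then $P(M)/M^n$ tends to infinity. In particular, $\nu_1(X)\ge1$.
\end{theorem}

\begin{proof}
Let $V:=V_M(z_0)$, with $z_0$ as in Lemma \ref{lsize}. If the conclusion fails, Theorem \ref{tprod} gives a constant $K$ such that $|V^{-1}V|\le K|V|$ for infinitely many $M$. By \cite{Tao}, Theorem 4.6, $V^{-1}$ is then covered by $O_K(1)$ left translates of an $O_K(1)$-approximate group. By \cite{BGT}, Theorem 1.6, such an approximate group is covered by $O_K(1)$ left cosets of a finite-by-nilpotent subgroup. So $V^{-1}$ is covered by $k$ left cosets of a finite-by-nilpotent subgroup $\Gamma_M\subset\Gamma$, with $k$ independent of $M$.

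By Montel's theorem, $e_M(z_0,x)$ tends to $0$ for each fixed $x$. So $V^{-1}$ contains the ball of radius $k$ of $\Gamma$ when $M$ is large. This ball meets at least $k+1$ left cosets of any subgroup of index greater than $k$. Thus $\Gamma_M$ has finite index. A finitely generated finite-by-nilpotent group is virtually nilpotent, which gives a contradiction.
\end{proof}

The bound $\nu_1\ge1$ is attained by the product of a curve of genus $2$ with an Abelian variety. We end with a question which lies between Theorems \ref{main} and \ref{tgap}.

\begin{question}
Assume that $\rho$ is generically large, and that $\Gamma$ has no infinite amenable normal subgroup. Is $\Omega^1_X$ big?
\end{question}

\end{document}
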